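\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dv}{\nabla\cdot}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}

\begin{document}
\title{On Stiff Pressure Laws and Global Regularity for the Two-Dimensional
Compressible Navier-Stokes-Fourier Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a viscous, heat-conducting compressible fluid on the
two-dimensional torus, with constant viscosities, pressure
$P(\rho)+R\rho\theta$ and conductivity $\kappa_0(1+\theta)^\alpha$,
$\alpha>0$. If $P$ is sufficiently stiff at high density, we prove that all
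smooth data with positive density and temperature generate global smooth
solutions. No smallness or symmetry is assumed, and the viscosities are
arbitrary. For $P=A\rho^\gamma$ and $\rho_0\le1$ the same holds once $\gamma$
is large in terms of the data. The proof shows that a focusing pressure wave
must either dissipate energy or leave energy behind at most of the scales it
crosses.
\end{abstract}

\section{Introduction}

This paper concerns the compressible Navier-Stokes-Fourier equations
\begin{equation}\label{NSF}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\rho\dot u+\nabla\big(P(\rho)+R\rho\theta\big)
   =\mu\Delta u+(\lambda+\mu)\nabla\dv u,\\
c_v\rho\dot\theta+R\rho\theta\,\dv u=\dv(\kappa(\theta)\nabla\theta)+\Phi
\end{cases}
\end{equation}
on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. The unknowns are the density $\rho$,
the velocity $u$ and the temperature $\theta$. We write
$\dot f=\partial_tf+u\cdot\nabla f$, and
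$\Phi=\frac\mu2|\nabla u+\nabla u^T|^2+\lambda(\dv u)^2$ is the viscous heating.
The coefficients $\mu,\lambda,c_v,R$ are constants, and
\begin{equation}\label{phys}
\mu,\ \lambda+\mu,\ c_v>0,\quad R\ge0,\quad
\kappa(\theta)=\kappa_0(1+\theta)^\alpha,\quad \kappa_0,\alpha>0 .
\end{equation}
The elastic pressure $P$ is smooth and positive on $(0,\infty)$. Its stiffness
is measured by the local adiabatic exponent $\Gamma(\rho)=\rho P'(\rho)/P(\rho)$.
We always assume that, for some constant $C_0$,
\begin{equation}\label{law}
\inf\Gamma>1,\qquad 0\le\rho\Gamma'(\rho)\le C_0\Gamma(\rho)\log\Gamma(\rho).
\end{equation}
The initial data satisfy
\begin{equation}\label{data}
(\rho_0,u_0,\theta_0)\in C^\infty(\mathbb T^2),\qquad \rho_0>0,\quad\theta_0>0 .
\end{equation}
By the classical local theory \cite{Nash,Valli} there is a unique maximal smooth
solution, and its density and temperature are positive. Our main result is that
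this solution is global for all data if $P$ is stiff enough.

\begin{thm}[No singularities]\label{T1}
For every $\alpha>0$ there is $k>0$ with the following property. Assume
\eqref{phys}, \eqref{law} and
\begin{equation}\label{stiff}
\limsup_{\rho\to\infty}\rho^{-k}\log\Gamma(\rho)>1 .
\end{equation}
Then for all data \eqref{data} the smooth solution of \eqref{NSF} exists for all
$t\ge0$, and $\rho$ is bounded on $[0,\infty)\times\mathbb T^2$.
\end{thm}

An example is $P(\rho)=\rho^2\exp(e^{\rho^{k+1}})$. Since \eqref{stiff} only
concerns the limit $\rho\to\infty$, the law may also agree with a given
$A\rho^\gamma$, $\gamma>1$, up to any prescribed density.

Our starting point is the scaling found by Lei and Xin \cite{LX} for the
barotropic equations, that is, for $R=0$ and $P=A\rho^\gamma$. If length has
dimension $1$, then $\rho$ has dimension $-\frac2{\gamma+1}$ and $u$ has
dimension $-\frac{\gamma-1}{\gamma+1}$. They used this to formulate and prove
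a criterion that excludes certain type I singularities. In the plane the energy
has dimension $\frac2{\gamma+1}$, so it is supercritical for every $\gamma$, but
only barely so for large $\gamma$. One may hope that stiffness closes this gap.
There is a real obstruction, however. Doubling the density takes about $\gamma$
doublings of the pressure. Sound is so fast that viscosity alone removes only a
fraction of order $1/\gamma$ of the energy of a focusing wave during each of
them. The two factors cancel, and the direct estimate works only for small
energy, however large $\gamma$ is. The main point of this paper is to gain a
power of $\log\gamma$ in this balance.

Let us recall what is known. In one dimension, large smooth solutions are global
by the work of Kazhikhov and Shelukhin \cite{KS}. In higher dimensions with
constant viscosities, global solutions were constructed near equilibrium
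\cite{MN,Hoff}, for small energy \cite{HLX,HL}, under scaling invariant
smallness conditions \cite{XZ}, and for a bulk viscosity that is large in terms
of the data \cite{DM}. For large data one has the weak solutions of Lions
\cite{Lions} and Feireisl \cite{Fei}. The book \cite{Fei} treats heat-conducting
fluids with a pressure of the form used here and $\alpha\ge2$. In three
dimensions smooth solutions can implode \cite{MRRS,BCG}; see \cite{GH} for the
full system. In two dimensions, unconditional results go back to Vaigant and
Kazhikhov \cite{VK}, who took $\lambda=\rho^\beta$ with $\beta>3$ in the
barotropic case. This was recently improved to $\beta>1$ in \cite{FJLL} and to
$\beta=1$ in \cite{FHL,LLY}. The result closest to Theorem \ref{T1} is that of
Lei and Song \cite{LS}, who treat the full system with large data, a power-law
conductivity and a density-dependent bulk viscosity. In all these unconditional
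results the bulk viscosity depends on the density. We know of no earlier global
regularity theorem for the multi-dimensional heat-conducting system with
constant viscosities and unrestricted data.

The second result concerns the polytropic elastic pressure. The normalization
$\rho_0\le1$ is the one used in the congestion limit $\gamma\to\infty$ of
\cite{LM}.

\begin{thm}\label{T2}
Assume \eqref{phys} and let $P=A\rho^\gamma$, $A>0$. Let the data satisfy
\eqref{data} and $\rho_0\le1$, and let $\varepsilon>0$. There is $\gamma_0$,
depending only on $\varepsilon$, $A$, the constants in \eqref{phys},
$\int\rho_0$, $\|u_0\|_{H^1}$ and $\|\theta_0\|_{L^\infty}$, such that for
$\gamma\ge\gamma_0$ the smooth solution is global and $\rho\le1+\varepsilon$
for all time.
\end{thm}

\begin{rem}
The density in Theorem \ref{T2} need not be close to a constant, and the
pressure is small wherever $\rho$ stays away from $1$ from below. So this is not
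a low Mach number regime. The density bounds in both theorems do not depend on
$\inf\rho_0$ or $\inf\theta_0$.
\end{rem}

\begin{rem}
We do not settle the case of a fixed polytropic exponent with unrestricted data,
nor the case $\alpha=0$. The growth \eqref{stiff} is very fast, and we do not
claim that it is necessary. The three-dimensional conjecture of \cite{LX} is not
addressed here.
\end{rem}

Both theorems follow from a quantitative statement. Put
$$H(\rho)=\rho\int_0^\rho\frac{P(z)}{z^2}dz,\qquad
E_0=\int\Big(\frac12\rho_0|u_0|^2+H(\rho_0)+c_v\rho_0\theta_0\Big)dx .$$

\begin{thm}\label{main}
For every $\alpha>0$ there is $k>0$ with the following property. Assume
\eqref{phys}--\eqref{data}. Let $N\ge100$ and $M>0$ be such that
\begin{equation}\label{N}
\mu,\ \lambda+\mu,\ c_v,\ \kappa_0,\ \textstyle\int\rho_0,\ M\in[N^{-1},N],\qquad
R,\ C_0,\ E_0,\ \|\nabla u_0\|_{L^2},\ \|\theta_0\|_{L^\infty}\le N .
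\end{equation}
Set $M_0=Me^{-1/N^2}$ and $\gamma=\Gamma(M)$, and suppose that
\begin{equation}\label{cond}
\rho_0\le M_0,\qquad P(M_0)\ge1,\qquad \log P(M)\le\gamma^{11/10},\qquad
\gamma\ge\exp(N^k).
\end{equation}
Then the smooth solution is global and $\rho<M$ for all time.
\end{thm}

Theorem \ref{main} is proved in Sections 3, 4 and 5. We use the effective
viscous flux and the material derivative estimates of Hoff \cite{Hoff} and
Desjardins \cite{Des}, the pressure estimate of Lions \cite{Lions}, the
temperature multipliers of Feireisl \cite{Fei}, and the argument along particle
paths of \cite{VK,Zl}. Counting the dissipation needed to cross successive
density levels also appears in \cite{LLY}. The decisive step is Lemma \ref{key}.
It looks backward from the first time at which the density reaches $M$, and
selects a pressure level which is nearly unoccupied at that time and whose time
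scale carries little dissipation. A particle cannot change its pressure by a
large factor without dissipation, so this level was nearly unoccupied earlier as
well. Hence little energy can have passed through it.

\section{Preliminaries and Proofs of Theorems \ref{T1} and \ref{T2}}

We first deduce the two theorems from Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{T1}]
Take $M$ large with $\log\Gamma(M)\ge M^k$, and let $N=M$. Then \eqref{N} and the
first two conditions in \eqref{cond} hold. Since $\Gamma$ is nondecreasing,
$\log P(M)\le\log P(1)+\gamma\log M\le\gamma^{11/10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $M=1+\varepsilon$. For $\gamma\ge2$ the energy $E_0$ is bounded independently
of $\gamma$. Fix $N$ such that \eqref{N} holds and $M_0\ge\sqrt M$. Then
\eqref{cond} holds for all large $\gamma$.
\end{proof}

From now on the hypotheses of Theorem \ref{main} are in force, and $[0,t^*]$ is
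an interval of existence on which $\rho\le M$. We write $\|\cdot\|_r$ for the
$L^r(\mathbb T^2)$ norm. Unless stated otherwise, $C$ depends only on $\alpha$,
and
$$f\lesssim g\quad\text{means}\quad f\le N^Cg .$$
The exponent $k$ is chosen last, so that every such factor $N^C$ is at most
$\log\gamma$. We set
$$\nu=2\mu+\lambda,\quad \Theta=1+\theta,\quad \bar P=P(M),\quad
D=\|\nabla u\|_2^2,$$
$$\Pi=P+R\rho\theta,\quad G=\nu\dv u-\Pi,\quad
\Omega=\partial_1u_2-\partial_2u_1 .$$
The momentum equation then reads $\rho\dot u=\nabla G+\mu\nabla^\perp\Omega$.

Mass and total energy are conserved. By Chebyshev's inequality and $\rho\le M$,
at each time $|u|+\Theta\lesssim1$ on a set of measure $\gtrsim1$. The Sobolev
inequality $\|f-\int f\|_r\le C\sqrt r\|\nabla f\|_2$ therefore gives
\begin{equation}\label{sob}
\|f\|_r\lesssim\sqrt r\,(1+\|\nabla f\|_2),\qquad 2\le r<\infty,
\end{equation}
for $f=u$ and for $f=\Theta^j$, $0<j\le1+\alpha$.

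For a pressure level $p\in[P(M_0),\bar P]$ let $\varrho(p)=P^{-1}(p)$ and
$$\Gamma_p=\Gamma(\varrho(p)),\qquad y(p)=\log\frac{\varrho(p)}{M_0}\in[0,N^{-2}],
\qquad H_p(\rho)=\rho\int_0^\rho\frac{(P(z)-p)_+}{z^2}dz .$$
Note that $dy=dp/(p\Gamma_p)$ and
\begin{equation}\label{ren}
\frac d{dt}\int H_p(\rho)\,dx=-\int(P-p)_+\dv u\,dx .
\end{equation}

\begin{lem}\label{eos}
For levels in $[P(M_0),\bar P]$ one has $\gamma^{0.99}\le\Gamma_p\le\gamma$, and
$\Gamma_p\le2\Gamma_{p'}$ if $p'\le p\le\gamma p'$. Moreover,
\begin{equation}\label{Hp}
\|P\|_1\lesssim\gamma,\qquad H_p\le\frac{P\,1_{\{P>p\}}}{\Gamma_p-1},\qquad
\int_{2p}^{\bar P}|\{P\ge p'\}|\frac{dp'}{\Gamma_{p'}}\le2\int H_p\,dx .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{law}, $\log\Gamma(M_0)\ge e^{-C_0/N^2}\log\gamma\ge0.99\log\gamma$, and
$d\log\Gamma_p/d\log p\le C_0\gamma^{-0.99}\log\gamma$. This proves the claims on
$\Gamma_p$. For $z\le\rho\le M$ we have $P(z)\ge P(\rho)(z/\rho)^\gamma$, so
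$P\le\gamma H$. If also $z\ge\varrho(p)$, then
$P(z)\le P(\rho)(z/\rho)^{\Gamma_p}$, which gives the bound on $H_p$. Finally,
the left side of the last inequality equals
$\int_{\{P\ge2p\}}\int_{\varrho(2p)}^{\rho}P(z)z^{-1}dz\,dx$, and
$P(z)/z\le2\rho(P(z)-p)/z^2$ in this integral.
\end{proof}

We shall need a version of the effective flux identity localized at a length
$\ell\in(0,1]$. Let $\cK=(1-\ell^2\Delta)^{-1}$. It acts on periodic functions by
convolution on $\mathbb R^2$ with a positive kernel $K$ of integral one, and
\begin{equation}\label{ker}
K(z)\le C\ell^{-2}\log\Big(2+\frac\ell{|z|}\Big)e^{-\frac{|z|}{2\ell}},\qquad
\ell^2|\nabla^jK(z)|\le C|z|^{-j}e^{-\frac{|z|}{2\ell}},\quad j=1,2 .
\end{equation}
In particular $\|\cK f\|_\infty\le C\ell^{-1}\|f\|_2$. Define
$$\xi=\ell^2\dv\cK(\rho u),\qquad
\cC(x)=\ell^2\int_{\mathbb R^2}\partial_i\partial_jK(z)
\big(u_j(x)-u_j(x-z)\big)(\rho u_i)(x-z)\,dz .$$

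\begin{lem}\label{flux}
One has
\begin{equation}\label{xi}
\dot\xi-\cC=\cK G-G,\qquad \|\cC\|_1\lesssim\ell\|\nabla u\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Apply $\ell^2\dv\cK$ to
$\partial_t(\rho u)+\partial_j(u_j\rho u)=\nabla G+\mu\nabla^\perp\Omega$ and use
$\ell^2\Delta\cK=\cK-1$. This gives the identity. The estimate follows from
\eqref{ker}, $\|\rho u\|_2\lesssim1$ and
$\|u-u(\cdot-z)\|_2\le|z|\|\nabla u\|_2$.
\end{proof}

\section{Energy Estimates}

This section contains two estimates. The first bounds the thermal pressure and
the dissipation independently of the stiffness. The second is a first order
estimate in which $\gamma$ and $\bar P$ may enter polynomially. Fix
$a=\frac12\min\{\alpha,1\}$, $s=\frac a{2+2a}$, and $q\ge4+\alpha$ so large that
$q'=\frac q{q-1}\le1+\frac a2$. H\"older's inequality and
$\int\rho\Theta\lesssim1$ give
\begin{equation}\label{int}
\int\rho\Theta^rdx\lesssim\|\Theta\|_q^{(r-1)q'},\qquad1\le r\le q .
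\end{equation}

\begin{lem}\label{heat}
For every interval $J\subset[0,t^*]$ with $|J|\le1$,
$$\int_J\big(\|\Theta\|_q^{1+a}+D\big)dt\lesssim1,\qquad
\int_J\|\rho\theta\|_2^2\,dt\lesssim|J|^s .$$
\end{lem}

\begin{proof}
Multiplying the temperature equation by $\Theta^{-a}$, we get
$$a\kappa_0\int\Theta^{\alpha-1-a}|\nabla\theta|^2+\int\Theta^{-a}\Phi
=\frac{c_v}{1-a}\frac d{dt}\int\rho\Theta^{1-a}+R\int\rho\theta\Theta^{-a}\dv u .$$
Since $\Phi\ge(\lambda+\mu)(\dv u)^2$, the last term is at most
$\int\Theta^{-a}\Phi+N^C\int\rho\Theta^2$. Using $2a\le\alpha$, \eqref{sob} and
\eqref{int}, we find
$$\int_J\|\Theta\|_q^{1+a}\lesssim1+\int_J\|\nabla\Theta^{\frac{1+a}2}\|_2^2
\lesssim1+\int_J\|\Theta\|_q^{1+\frac a2}.$$
Young's inequality bounds the left side. As
$\|\rho\theta\|_2^2\lesssim\|\Theta\|_q^{1+a/2}$, the estimate for $\rho\theta$
follows by H\"older's inequality. The bound on $\int_JD$ now comes from
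$$\frac d{dt}\int\Big(\frac12\rho|u|^2+H\Big)+\mu D+(\lambda+\mu)\|\dv u\|_2^2
=R\int\rho\theta\,\dv u .\qedhere$$
\end{proof}

Next set $V=\Theta^{1+\alpha}$, $B=\|\sqrt\rho\,\dot u\|_2$ and
$$Y=\int\Big(\frac{G^2}\nu+\mu\Omega^2\Big),\qquad Z=\int\rho\Theta^{2+\alpha},
\qquad\cZ=1+B^2+\|\nabla V\|_2^2 .$$

\begin{lem}\label{H1}
There is $C_1=C_1(\alpha)$ such that $\cY=Y+N^{C_1}Z+\gamma^2\bar P^2$ satisfies
$$\frac{d\cY}{dt}+\frac12\cZ\lesssim(1+D)\cY\log\cY,\qquad D\lesssim\cY,\qquad
\|\nabla u\|_4^2\lesssim\cY+\cZ .$$
\end{lem}

\begin{proof}
We have $D\lesssim Y+\|\Pi\|_2^2\lesssim\cY$ and
$\|\nabla G\|_2+\|\nabla\Omega\|_2\lesssim B$. By \eqref{sob},
$\|\Theta\|_q^{1+\alpha}\lesssim\cZ^{1/2}$, so \eqref{int} gives
$\|\rho\theta\|_4^2\lesssim\cZ^{3/4}$. The $L^4$ estimate for the div-curl system
and Ladyzhenskaya's inequality now yield
\begin{equation}\label{L4}
\|\nabla u\|_4^2\lesssim\Xi:=\|G\|_4^2+\|\Omega\|_4^2+\|\Pi\|_4^2
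\lesssim\cY+\cY^{1/2}\cZ^{1/2}+\cZ^{3/4}.
\end{equation}
Multiply the momentum equation by $\dot u$, and use
$\nu\dv\dot u=\dot G+\dot\Pi+\nu\partial_iu_j\partial_ju_i$ and
$\operatorname{curl}\dot u=\dot\Omega+\Omega\dv u$. This gives
$$\frac12\frac{dY}{dt}+B^2=-\frac1\nu\int G\dot\Pi
+\int\Big(\frac{G^2}{2\nu}-\frac\mu2\Omega^2\Big)\dv u
-\int G\,\partial_iu_j\partial_ju_i ,$$
where
$$\dot\Pi=\frac R{c_v}\Big(\frac{\kappa_0}{1+\alpha}\Delta V+\Phi\Big)
-\Big(\Gamma(\rho)P+\Big(R+\frac{R^2}{c_v}\Big)\rho\theta\Big)\dv u .$$
The right side is therefore
$\lesssim D^{1/2}\Xi+\gamma\bar PY^{1/2}D^{1/2}+B\|\nabla V\|_2$. By \eqref{L4}
and Young's inequality,
\begin{equation}\label{Y}
\frac{dY}{dt}+B^2\lesssim(1+D)\cY+\|\nabla V\|_2^2 .
\end{equation}
Multiplying the temperature equation by $V$ gives
\begin{equation}\label{Z}
\frac{dZ}{dt}+N^{-C}\|\nabla V\|_2^2\lesssim\int\rho\Theta^{3+\alpha}+\int V|\nabla u|^2 .
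\end{equation}
By \eqref{int}, the first term is $\lesssim\cZ^{(2+\alpha)q'/(2+2\alpha)}$, and
this exponent is less than one. For the second term take $r=\log\cY\ge20$. By
\eqref{sob} and \eqref{L4},
$$\int V|\nabla u|^2\le\|V\|_rD^{1-\frac2r}\|\nabla u\|_4^{\frac4r}
\lesssim\sqrt r\,(1+D)\cZ^{\frac12+\frac2r}.$$
We use Young's inequality and $\cY^{1/r}=e$. For any fixed $C'$, this is at most
$N^{-C'}\cZ$ plus a term $\lesssim r(1+D)^2\lesssim(1+D)\cY\log\cY$. Adding
$N^{C_1}$ times \eqref{Z} to \eqref{Y}, with $C_1$ large, proves the lemma.
\end{proof}

\section{Decay of the Energy at High Pressure}

For a level $p\in[P(M_0),\bar P]$ let
$J_p=[t^*-\frac1{\gamma p},t^*]\cap[0,t^*]$ and
$$\cE(p)=\sup_{t\in J_p}\int\Big(\rho\big(|u|-\sqrt p\big)_+^2+H_p(\rho)\Big)dx
+\int_{J_p}D\,dt .$$
By Lemma \ref{heat}, $\cE(p)\le\omega_0^2$ for all $p$, where $\omega_0=N^C$. We
fix $L=N^{C_2}\ge256N^2\omega_0$, with $C_2(\alpha)$ large enough for the next
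proof. \emph{The constants implicit in $\lesssim$ do not depend on $C_2$.} We
then take $k$ so large that $\gamma\ge\exp(L^5)$.

\begin{lem}\label{key}
Suppose that $\frac18N^{-2}\le y(p_0)\le\frac14N^{-2}$ and $\cE(p_0)\le\omega^2$,
where $\gamma^{-3/2}\le\omega\le\omega_0$. Put $h=\omega/L+\gamma^{-2/5}$. Then
there is a level $p_*>p_0$ with
$$y(p_*)\le y(p_0)+8h,\qquad\cE(p_*)\le\omega^2/4 .$$
\end{lem}

\begin{proof}
We consider the levels $p$ with $h\le y(p)-y(p_0)\le7h$. By Lemma \ref{eos},
\begin{equation}\label{big}
p_0\ge\exp(\gamma^{0.9}),\qquad p\ge p_0\exp(\gamma^{1/2}).
\end{equation}
To such a level we attach
$$\Gamma=\Gamma_p,\qquad\tau=\frac\omega p,\qquad\ell=\omega\sqrt{\frac\Gamma p},
\qquad I=[t^*-\tau,t^*]\cap[0,t^*].$$
Thus $\tau$ is the time that sound needs to cross the length $\ell$. We have
$\ell\le1$ and $I\subset J_{p_0}$. Let
$\beta=\min\{L,\gamma^{19/10}\omega^2\}$. We shall often use
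\begin{equation}\label{rel}
p\ell^2=\Gamma\omega^2,\qquad\frac{\tau\omega}\ell=\frac\ell\Gamma,\qquad
\frac{\sqrt\beta}\Gamma\le\gamma^{-1/25}\omega\le L^{-10}\omega .
\end{equation}

\emph{Step 1. Choice of the level.} We claim that $p$ can be chosen so that
\begin{equation}\label{good}
\int_I\|\nabla u\|_2\,dt\le\frac{\sqrt\beta\,\ell}\Gamma,\qquad
\big|\{P(t^*)\ge e^{-L^4}p\}\big|\le L^{-6}\ell^2 .
\end{equation}
Hardy's inequality in the variable $\tau$ gives
$$\int\frac1\tau\Big(\int_I\|\nabla u\|_2\,dt\Big)^2\frac{dp}p
\le4\int_{J_{p_0}}D\,dt\le4\omega^2,$$
where we integrate over the levels under consideration. If the first condition
in \eqref{good} fails, the integrand exceeds $\beta\omega/\Gamma_p$. Such levels
therefore have $dy$-measure at most $4\omega/\beta\le4h$. If the second condition
fails, then $p'=e^{-L^4}p\ge2p_0$ satisfies
$|\{P(t^*)\ge p'\}|>L^{-6}e^{-L^4}\omega^2\Gamma_{p'}/p'$. By \eqref{Hp}, such
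levels have $dp/p$-measure at most $2L^6e^{L^4}$, hence $dy$-measure at most
$2L^6e^{L^4}\gamma^{-0.99}\le h$. The available levels have measure $6h$, and the
claim follows.

Fix such a $p$. By Lemma \ref{heat} and \eqref{big}, the thermal pressure is
negligible on $I$:
\begin{equation}\label{th}
\int_I\|\rho\theta\|_2^2\,dt\le\gamma^{-4},\qquad
\int_I\|\rho\theta\|_2\,dt\le\gamma^{-2}\sqrt\tau\le\frac{\sqrt\beta\,\ell}\Gamma .
\end{equation}

\emph{Step 2. The set of high pressure is small throughout $I$.} Put
$p_1=L^{-2}p$ and $S(t)=\{P(t)\ge p_1/2\}$. Let $X(t,x)$ be the flow of $u$ with
$X(t^*,x)=x$. It maps $\rho(t^*)dx$ to $\rho(t)dx$. Since the material derivative
of $\log\rho$ is $-\dv u$, \eqref{good} gives, for $t\in I$,
$$\big\|\log\rho(t,X(t,\cdot))-\log\rho(t^*,\cdot)\big\|_{L^2(\rho(t^*)dx)}
\le\int_I\|\sqrt\rho\,\dv u\|_2\lesssim\frac{\sqrt L\,\ell}\Gamma .$$
If a particle lies in $S(t)$ and has pressure below $e^{-L^4}p$ at time $t^*$,
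this difference is at least $L^4/(2\Gamma)$. Such particles have mass
$\lesssim L^{-7}\ell^2$. The remaining particles of $S(t)$ are controlled by the
second condition in \eqref{good}. As $\rho\ge M_0$ on $S(t)$, we obtain
\begin{equation}\label{S}
|S(t)|\lesssim L^{-6}\ell^2,\qquad t\in I .
\end{equation}

\emph{Step 3. The pressure on this set is small on average.} Let
$b=\phi(P/p_1)$, where $0\le\phi\le1$ is a fixed smooth function which vanishes
on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Then
$$\partial_tb+\dv(bu)=\tilde b\,\dv u,\qquad|\tilde b|\le C\Gamma\,1_{S(t)} .$$
We claim that
\begin{equation}\label{P}
\int_I\int Pb\,dx\,dt\lesssim L^{-3/2}\omega\ell^2 .
\end{equation}
By \eqref{xi}, $P=\cK P+(1-\cK)(\nu\dv u-R\rho\theta)+\dot\xi-\cC$. Hence
\begin{align*}
\int Pb={}&\int P\,\cK b+\int b\big[(1-\cK)(\nu\dv u-R\rho\theta)-\cC\big]\\
&+\frac d{dt}\int b\xi-\int\xi\tilde b\,\dv u .
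\end{align*}
Since $P\le Pb+p_1$ and $\|\cK b\|_\infty\le C\ell^{-1}|S|^{1/2}\le\frac12$, the
first term on the right is at most $\frac12\int Pb+p_1|S|$. Here
$\tau p_1|S|\lesssim L^{-8}\omega\ell^2$. By \eqref{xi} and
\eqref{rel}--\eqref{S}, the time integral of the second term is
$\lesssim\sqrt\beta\,\ell^2/\Gamma\le L^{-10}\omega\ell^2$.

For the last two terms, use $\cE(p_0)\le\omega^2$ to write $\rho u=f_1+f_2$ with
$\|f_1\|_2\lesssim\omega$ and $\|f_2\|_\infty\lesssim\sqrt{p_0}\le\omega/\ell$.
The kernel $\ell^2\nabla K$ has $L^{3/2}$ norm at most $C\ell^{1/3}$ and $L^1$
norm at most $C\ell$. So $\xi$ is the sum of a function with $L^6$ norm
$\lesssim\ell^{1/3}\omega$ and one with $L^\infty$ norm $\lesssim\omega$. By
\eqref{S},
$$\|\xi\|_{L^2(S(t))}\lesssim L^{-2}\omega\ell .$$
Thus $|\int b\xi|\lesssim L^{-5}\omega\ell^2$, and by \eqref{good},
$$\int_I\int|\xi\tilde b\,\dv u|\lesssim\Gamma\cdot L^{-2}\omega\ell\cdot
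\frac{\sqrt L\,\ell}\Gamma=L^{-3/2}\omega\ell^2 .$$
This proves \eqref{P}.

\emph{Step 4. A good starting time.} Suppose that $\tau\le t^*$. By
\eqref{good}, \eqref{P}, \eqref{rel} and Lemma \ref{eos}, there is
$t_1\in[t^*-\tau,t^*-\frac\tau2]$ with
\begin{equation}\label{t1}
\|\nabla u(t_1)\|_2\lesssim\frac{\sqrt\beta\,\omega}\ell,\qquad
\int H_{p_1}(t_1)\le\frac4\Gamma\int Pb(t_1)\lesssim L^{-3/2}\omega^2 .
\end{equation}
If $\tau>t^*$, the same two bounds hold for $t_1=0$, because $\rho_0\le M_0$ and
$\omega^2/\ell^2=p/\Gamma$ is very large by \eqref{big}. Let $w=w(x)$ be the
mollification of $u(t_1)$ at the scale $L^{-2/3}\ell$. Then
\begin{equation}\label{w}
\|u(t_1)-w\|_2^2\lesssim L^{-1/3}\omega^2,\quad
\|\nabla w\|_2\lesssim\frac{\sqrt\beta\,\omega}\ell,\quad
\|\nabla w\|_\infty\lesssim\frac{L^{2/3}\sqrt\beta\,\omega}{\ell^2}.
\end{equation}
We also have $\log(L/\ell)\le\gamma^2$ by \eqref{cond}. So \eqref{sob} with
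$r=\gamma^2$ gives $\|w\|_\infty\le\gamma^2\sqrt p$.

\emph{Step 5. The relative energy.} Let
$\cF=\int(\frac12\rho|u-w|^2+H_{p_1})\,dx$, and split $P=P^-+P^+$ with
$P^+=(P-p_1)_+\le Pb$. By \eqref{t1} and \eqref{w},
$\cF(t_1)\lesssim L^{-1/3}\omega^2$. The momentum equation and \eqref{ren} give
\begin{align*}
\frac{d\cF}{dt}+\mu D\le{}&\int\big(\mu\nabla u:\nabla w+(\lambda+\mu)\dv u\,\dv w\big)
-\int\rho(u\cdot\nabla w)\cdot(u-w)\\
&+\int P^-\dv(u-w)-\int P^+\dv w+R\int\rho\theta\,\dv(u-w).
\end{align*}
We integrate over $[t_1,t]\subset I$ and estimate the five terms in order, using
\eqref{rel}, \eqref{good} and \eqref{w}.

The first is $\lesssim\beta\omega/\Gamma\le L^{-9}\omega^2$. Since
$\|\sqrt\rho\,u\|_2\lesssim1$, the second is
$$\lesssim\tau\|\nabla w\|_\infty\sup_{[t_1,t^*]}\cF^{1/2}
\lesssim L^{-9}\omega\sup_{[t_1,t^*]}\cF^{1/2}.$$
For the third, \eqref{Hp} at the level $p_0$ and \eqref{big} give
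$$\|P^-\|_2^2=\int_0^{p_1}2p'|\{P\ge p'\}|\,dp'
\le4p_0\|P\|_1+4p_1\Gamma\omega^2\lesssim\Big(\frac{\Gamma\omega^2}{L\ell}\Big)^2 .$$
As $\int_I\|\nabla(u-w)\|_2\lesssim\sqrt L\,\ell/\Gamma$, the third term is
$\lesssim L^{-1/2}\omega^2$. By \eqref{P}, the fourth is
$\lesssim L^{\frac23+\frac12-\frac32}\omega^2=L^{-1/3}\omega^2$. By \eqref{th},
the fifth is at most $\frac\mu2\int_{t_1}^tD$ plus a quantity
$\lesssim\gamma^{-4}+\beta\omega/\Gamma\lesssim L^{-9}\omega^2$. Altogether,
$$\sup_{[t_1,t^*]}\cF+\int_{t_1}^{t^*}D\,dt\lesssim L^{-1/3}\omega^2 .$$
Now take $p_*=\gamma^4p$. Then $y(p_*)\le y(p_0)+8h$ and
$J_{p_*}\subset[t_1,t^*]$. Also $H_{p_*}\le H_{p_1}$ and
$(|u|-\sqrt{p_*})_+\le|u-w|$. Hence $\cE(p_*)\lesssim L^{-1/3}\omega^2$, which
gives $\cE(p_*)\le\omega^2/4$ for $C_2$ large.
\end{proof}

\begin{cor}\label{small}
There is a level $p\ge\exp(\gamma^{0.9})$ with $y(p)\le\frac14N^{-2}$ and
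$\cE(p)\le\gamma^{-3}$.
\end{cor}

\begin{proof}
Start at the level with $y=\frac18N^{-2}$. Apply Lemma \ref{key} with
$\omega=2^{-j}\omega_0$, $j=0,1,\dots$, as long as $\omega\ge\gamma^{-3/2}$.
There are at most $4\log\gamma$ steps. The total increase of $y$ is at most
$16\omega_0/L+32\gamma^{-2/5}\log\gamma\le\frac18N^{-2}$, so the lemma applies at
every step.
\end{proof}

\section{Blowup Criterion and Proof of Theorem \ref{main}}

We first turn Corollary \ref{small} into a pointwise bound.

\begin{lem}\label{dens}
One has $\rho<M$ throughout the interval of existence.
\end{lem}

\begin{proof}
Otherwise let $t^*>0$ be the first time at which $\rho$ takes the value $M$. Take
$p$ from Corollary \ref{small}, and put
$$n=\gamma^{6/5},\qquad\eta=e^{-n},\qquad\ell^{-2}=\gamma^2p,\qquad
p^\sharp=\gamma^5p .$$
Then $y(p^\sharp)\le\frac12N^{-2}$.

If $t^*<\frac1{\gamma p}$, set $t_0=0$. Otherwise, by Lemma \ref{heat}, choose
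$t_0$ in the first half of $J_p$ with
$D(t_0)+\|\Theta(t_0)\|_q\lesssim\gamma p$. In both cases \eqref{cond} gives
$\log\cY(t_0)\le C\gamma^{11/10}$. On $J=[t_0,t^*]$ we have
$\int_J(1+D)\le2\gamma^{-3}$. Lemma \ref{H1} and Gronwall's inequality for
$\log\cY$ yield
\begin{equation}\label{crude}
\sup_JD+\int_J\|\nabla u\|_4^2\,dt\le\exp(C\gamma^{11/10})\le\eta^{-1/2}.
\end{equation}

We estimate $\xi$, $\cC$ and $\cK P$ on $J$ by splitting the kernels in
\eqref{ker} at $|z|=\eta$. Using $\cE(p)\le\gamma^{-3}$, \eqref{sob} and
\eqref{crude}, we get
$$\|\xi\|_\infty\lesssim\sqrt n\,\gamma^{-3/2}+\ell\sqrt p+\eta^{1/2}\|u\|_4
\lesssim\gamma^{-1/2}.$$
Morrey's inequality $|u(x)-u(x-z)|\le C|z|^{1/2}\|\nabla u\|_4$, together with
\eqref{sob} for $r=n$, gives
$\|u\|_\infty\lesssim\sqrt{n(1+D)}+\eta^{1/2}\|\nabla u\|_4$. Therefore
$$\|\cC\|_\infty\lesssim\|u\|_\infty\big(n\|u\|_\infty+\eta^{1/2}\|\nabla u\|_4\big)
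\lesssim n^2(1+D)+n\eta\|\nabla u\|_4^2,$$
and $\int_J\|\cC\|_\infty\,dt\lesssim\gamma^{-1/2}$. Finally,
$$\|\cK G\|_\infty\lesssim\ell^{-2}\big(n\|P\|_1+\eta\bar P\big)
+\ell^{-1}\big(D^{1/2}+\|\rho\theta\|_2\big)
\lesssim\gamma^{21/5}p+D+\|\rho\theta\|_2^2 .$$
Here $\int_J(D+\|\rho\theta\|_2^2)\lesssim\gamma^{-3}$ by Corollary \ref{small}
and Lemma \ref{heat}.

The continuity equation and \eqref{xi} imply
$$(\partial_t+u\cdot\nabla)(\nu\log\rho-\xi)+P+R\rho\theta=-\cK G-\cC .$$
Follow a particle whose density is $M$ at time $t^*$. Let $t_2\in J$ be the
smallest time such that its pressure $P$ is at least $p^\sharp$ on $[t_2,t^*]$.
Integrating along its path, and using $R\rho\theta\ge0$, we obtain
$$\nu\log\frac M{\rho(t_2)}+\frac12p^\sharp(t^*-t_2)\lesssim\gamma^{-1/2}.$$
Both terms on the left are nonnegative. If $P=p^\sharp$ at time $t_2$, the first
is at least $\frac12\nu N^{-2}$. If not, then $t_2=t_0$, and $t_0>0$ because
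$\rho_0\le M_0$. The second term is then at least $\gamma^4/4$. Either case
contradicts $\gamma\ge\exp(N^k)$.
\end{proof}

It remains to show that a solution with bounded density can be continued. For
barotropic flows in the plane such criteria are known \cite{Des,JW,SZ}. We give
the argument for \eqref{NSF}.

\begin{lem}\label{cont}
If $T<\infty$ and $\rho\le M$ on $[0,T)$, then the smooth solution extends beyond
$T$.
\end{lem}

\begin{proof}
In this proof $C$ may depend on $T$, the coefficients, $P$ and the data. Lemmas
\ref{heat} and \ref{H1} give
$$\sup_{t<T}\cY+\int_0^T\cZ\,dt\le C .$$
Since $Z$ is bounded, H\"older's inequality and \eqref{sob} give
$\int\rho\Theta^4\le C\|\Theta\|_{2+4/\alpha}^2\le C\cZ$. As in \eqref{L4}, it
follows that
\begin{equation}\label{Z4}
\|\nabla u\|_4^4+\|\Pi\|_4^4+\|V\|_4^2\le C\cZ .
\end{equation}
Following \cite{Hoff}, apply $\partial_t+\dv(u\,\cdot)$ to the momentum equation
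and multiply by $\dot u$. This gives
\begin{align}\label{h2}
\frac{d}{dt}B^2+\mu\|\nabla\dot u\|_2^2
&\le C\big(\|\nabla u\|_4^4+\|\Pi\nabla u\|_2^2+\|\dot\Pi\|_2^2\big)\nonumber\\
&\le C\big(\cZ+\|\sqrt\rho\,\dot\theta\|_2^2\big).
\end{align}
Next multiply the temperature equation by $\dot V$. Write
$\int\Phi\dot V=\frac d{dt}\int\Phi V-\int(\dot\Phi+\Phi\dv u)V$, and note that
$|\dot\Phi|\le C(|\nabla u||\nabla\dot u|+|\nabla u|^3)$. We obtain
\begin{align}\label{t2}
&\frac d{dt}\Big(\frac{\kappa_0}{2+2\alpha}\|\nabla V\|_2^2-\int\Phi V\Big)
+c_v\|\sqrt\rho\,\dot\theta\|_2^2\nonumber\\
&\qquad\le C\int\big(|\nabla u||\nabla V|^2+V|\nabla u||\nabla\dot u|
+V|\nabla u|^3+V^2|\nabla u|^2\big).
\end{align}
The temperature equation also gives
$\|\nabla^2V\|_2^2\le C(\|\sqrt\rho\,\dot\theta\|_2^2+\cZ)$. By \eqref{Z4} and
Ladyzhenskaya's inequality, the right side of \eqref{t2} is at most
$$\epsilon\big(\|\nabla\dot u\|_2^2+\|\sqrt\rho\,\dot\theta\|_2^2\big)+C_\epsilon\cZ^2$$
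for any $\epsilon>0$. Moreover
$\int\Phi V\le C\|V\|_4\|\nabla u\|_2\|\nabla u\|_4\le C\cZ^{3/4}$. Add a small
multiple of \eqref{h2} to \eqref{t2}. Since $\cZ\in L^1(0,T)$, Gronwall's
inequality shows that $\cZ$ is bounded and that
$$f:=2+\|\dot u\|_{H^1}+\|V\|_{H^2}\in L^2(0,T).$$
Here the mean of $\dot u$ is controlled by $B+\|\nabla\dot u\|_2$, because the
total mass is positive.

It follows that $\|G\|_{W^{1,4}}+\|\Omega\|_{W^{1,4}}+\|\theta\|_{W^{1,4}}\le Cf$.
Hence
$$\|\dv u\|_\infty+\|\Omega\|_\infty\le Cf,\qquad
\|\nabla^2u\|_4\le Cf(1+\|\nabla\rho\|_4).$$
We use the logarithmic inequality of Beale--Kato--Majda type \cite{BKM},
$$\|\nabla u\|_\infty\le C\big(1+\|\nabla u\|_2+\|\dv u\|_\infty+\|\Omega\|_\infty\big)
\log\big(e+\|\nabla^2u\|_4\big),$$
in the estimate
$\frac d{dt}\|\nabla\rho\|_4\le C(\|\nabla u\|_\infty\|\nabla\rho\|_4+\|\nabla^2u\|_4)$.
This yields
$$\frac d{dt}\log(e+\|\nabla\rho\|_4)\le Cf^2\log(e+\|\nabla\rho\|_4).$$
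So $\nabla\rho\in L^\infty(0,T;L^4)$ and $\nabla u\in L^2(0,T;L^\infty)$. The
continuity equation now bounds $\rho$ from below. The maximum principle bounds
$\theta$ from above and away from zero, and the momentum equation gives
$u\in L^\infty(0,T;H^2)$.

The equations for $u$ and $\theta$ are thus uniformly parabolic up to time $T$.
The density is H\"older continuous, and the source term in the temperature
equation lies in $L^\infty(0,T;L^r)$ for all $r<\infty$. The linear parabolic
theory \cite{LSU} and the transport equation then bound all higher norms in the
usual way. The local theory continues the solution beyond $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{dens}, $\rho<M$ on the maximal interval of existence. By Lemma
\ref{cont}, this interval is $[0,\infty)$.
\end{proof}

\end{document}
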